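\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\wot}{\mathbin{\overline\otimes}}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newenvironment{pf}{\begin{proof}[\textbf{Proof}]}{\end{proof}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

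\title{\sc Cocycle Actions of $\R^m$ on ${\rm II}_1$ Factors\\
That Cannot Be Untwisted}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction and Summary}

The symmetries of a factor $M$ are often given only up to inner
automorphisms. This happens, for instance, as soon as one cuts down a
group action by a projection that is not invariant. What remains is a
{\bf cocycle action} of the locally compact group $\Gamma$, i.e.\ a pair
of Borel maps $\alpha:\Gamma\to{\rm Aut}(M)$ and
$u:\Gamma\times\Gamma\to{\rm U}(M)$ with
$$
\alpha_g\alpha_h=\Ad(u_{g,h})\,\alpha_{gh},\qquad
u_{g,h}\,u_{gh,k}=\alpha_g(u_{h,k})\,u_{g,hk}.
$$
One says that $u$ is a {\bf coboundary} if
$w_g\alpha_g(w_h)u_{g,h}w_{gh}^*=1$ for some Borel map
$w:\Gamma\to{\rm U}(M)$. In that case the {\bf kernel}
$\Gamma\to{\rm Out}(M)$ of $\alpha$ lifts to a continuous action. The
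vanishing cohomology problem asks when this is so.

Let us recall what is known. Sutherland \cite[Thm.~4.1.3]{Su} proved that
$u$ is always a coboundary if $M$ is properly infinite, so the problem
concerns ${\rm II}_1$ factors; for locally compact groups it is listed
in the introduction of \cite{Ni1}. Some outerness has to be assumed, as
the scalar Heisenberg cocycle of $\R^2$ shows. The standard assumption is
that $(\alpha,u)$ is {\bf strictly outer},
$M'\cap(M\rtimes_{\alpha,u}\Gamma)=\C$, which for discrete groups is
freeness.

Non-amenable groups can have cocycles that do not vanish. The first
examples are due to Connes and Jones \cite{CJ}, and Popa \cite{Po1}
obtained others by cutting down Bernoulli actions. For amenable groups
the results have been affirmative. Vanishing was proved for finite
groups by Jones and Sutherland \cite{Jo,Su}, for countable amenable
groups and the hyperfinite factor by Ocneanu \cite{Oc}, and finally by
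Popa \cite[Thm.~0.1]{Po2} for every free cocycle action of a countable
amenable group on an arbitrary ${\rm II}_1$ factor. In the non-discrete
case it holds under the Rohlin property for $\R$ \cite[Thm.~5.5]{MT} and
for locally compact abelian groups \cite{Shi}. Recently Nishihara has
proved it for strictly outer cocycle actions of compact groups on the
hyperfinite factor \cite{Ni1}, and for centrally free cocycle actions of
amenable groups with a compact open subgroup \cite{Ni2}.

These results leave open whether Popa's theorem holds for amenable
locally compact groups. We prove that it does not, even for connected
abelian groups (Theorem \ref{ThmMain} and Corollary \ref{CorMain}):

\begin{quote}\it
There is an integer $m_0$ such that for every $m\ge m_0$ the group
$\R^m$ has a strictly outer cocycle action on a separable ${\rm II}_1$
factor $M$ whose cocycle is not a coboundary. Its kernel does not lift
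to an action, neither on $M$ nor on any amplification $M^t$,
$0<t<\infty$.
\end{quote}

\noindent
The same holds for $\R^m\times\Lambda$, where $\Lambda$ is any second
countable locally compact group. This includes every second countable
locally compact abelian group whose vector part has dimension at least
$m_0$. The value of $m_0$ given by the proof is very large, and we do not
determine the least possible one.

The obstruction is analytic. If the kernel lifted, then in a suitable
enlargement of $M\wot B(L^2(\R^m))$ there would be projections of
arbitrarily small trace that move slowly under $\R^m$. We construct
actions for which the trace of a slowly moving projection is bounded
from below. Such a bound is first proved for a non-amenable Lie group
$G$ of large dimension. We then magnify smaller and smaller
neighbourhoods of the identity, so that $G$ turns into the abelian group
$\R^{\dim G}$, and rescale the trace so that the bound survives.

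\medskip
The paper is arranged as follows.

Section \ref{SecCuts} contains an entropy inequality for random words
whose letters have a position in $\R^n$. Roughly speaking, if $n$ is
large, a word that is insensitive to translations and stays in a bounded
region cannot be cut into two nearly independent halves at many
different places. This is the only point where the dimension has to be
large. The proof compares a near-maximiser of an entropy functional with
its modifications, a method we take from Gowers, Green, Manners and Tao
\cite{GGMT}.

In section \ref{SecModels} we deduce an $L^2$--$L^3$ estimate for free
Bogoliubov actions of $G={\rm SL}_2(\R)^n\times\R^j$, and from it the
lower bound for slowly moving projections.

Section \ref{SecLimit} carries out the magnification by means of an
equicontinuous ultraproduct (cp.\ \cite{MT}). In section
\ref{SecSemicircular} we adjoin operator valued semicircular elements in
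the sense of Shlyakhtenko \cite{Shl}, and in section \ref{SecOuter} we
show that they make the action strictly outer. Section \ref{SecCorners}
completes the proof.

The appendix collects the standard facts on entropy and on traces that
are used along the way.

\section{Words and Models}

\subsection{Cut Words and their Entropy}\label{SecCuts}

We write $H$, $h$, $I$ and $D$ for Shannon entropy, differential
entropy, mutual information and relative entropy (see section
\ref{SecAppEntropy}).

An {\bf alphabet} is a standard Borel space $\sA$ with a Borel action
$(y,x)\mapsto y+x$ of $\R^n$ and a Borel map $\pos:\sA\to\R^n$ such that
$\pos(y+x)=\pos(y)+x$. The group $\R^n$ acts letterwise on the set of
{\bf words} $\sW:=\coprod_{d\ge0}\sA^d$ and on tuples of words. The
length of $w$ is $|w|$, the reversed word is $\overline w$, and $ww'$ is
the concatenation. Note that the pair $(w,w')$ carries more information
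than $ww'$, namely the place of the cut.

\begin{defi}
A {\bf cut word} is a random pair $(L,R)$ of non-empty words of bounded
length such that the position $P$ of the first letter of $R$ is bounded.
A {\bf noise} is a bounded random vector $\xi\in\R^n$ which is
independent of $(L,R)$ and has $h(\xi)>-\infty$.
\end{defi}

Let $Z$ be a tuple of random words and $T$ any random variable, with
$(Z,T)$ independent of $\xi$. We measure how sensitive $Z$ is to
translations by
$$
a(Z):=I(\xi:Z+\xi),\qquad a(Z|T):=I(\xi:Z+\xi\,|\,T).
$$

\begin{lem}\label{LemAsym}
Let $Z,Z'$ be tuples of random words, let $\xi'$ be a copy of $\xi$, and
assume that $(Z,Z',T)$, $\xi$ and $\xi'$ are independent. Then
\begin{itemize}
\item[$(i)$] $a(Z)\le a(Z,Z')$ and $a(Z)\le a(Z|T)\le a(Z)+I(Z:T)$;
\item[$(ii)$] $a(Z+\xi')\le a(Z)$ and
$I(Z'+\xi':Z+\xi')\le I(Z':Z)+a(Z)$;
\item[$(iii)$] $I(\xi+\xi':Z+\xi+\xi')\le 2a(Z)$;
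\item[$(iv)$] $h(\xi)\le h(P+\xi)\le h(P)+a(R)$ for a cut word with
$a(R)<\infty$.
\end{itemize}
\end{lem}

\begin{pf}
The first statements of $(i)$ and $(ii)$ are data processing. We have
$a(Z|T)=a(Z)+I(\xi:T|Z+\xi)$, and the last term is at most
$I(\xi,Z:T)=I(Z:T)$. Further,
$I(Z'+\xi':Z+\xi')\le I(Z',\xi':Z+\xi')=a(Z)+I(Z':Z)$. The left side of
$(iii)$ is at most $I(\xi:Z+\xi'+\xi)+I(\xi':Z+\xi')$. Finally,
$h(P+\xi)\ge h(P+\xi|P)=h(\xi)$ and
$h(P+\xi)-h(P)=I(\xi:P+\xi)\le a(R)$.
\end{pf}

\begin{thm}\label{ThmCut}
There is an absolute constant $n_0$ such that for $n\ge n_0$, every
alphabet, every cut word and every noise
$$
H\big(|L|\ \big|\ LR\big)\le
96+\tfrac13\Big(I(L:R)+a(R)+\big(h(P)-h(\xi)\big)^+\Big).
$$
\end{thm}

\begin{pf}
We introduce a functional $J$ and assume that its supremum is large. In
Step 1 we find one random word with three different cuts, each of which
nearly maximises $J$. In Steps 2 to 4 we modify these cut words in
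several ways. No modification can increase $J$ by much, and this forces
one of the right halves to be almost insensitive to the noise. In Step 5
we double the noise, which then increases $J$ by a multiple of $n$.

Let $c\ge1$ and $0<\varepsilon\le 1/(3c+6)$. We shall choose first $c$
and then $\varepsilon$ as absolute constants. The function
$\psi(t):=\varepsilon ct+\log(1+\varepsilon t)$, $t\ge 0$, is concave,
and
\begin{equation}\label{EqSlope}
\varepsilon c\le\psi'\le\varepsilon(c+1).
\end{equation}
Fix the alphabet and a number $d$. A {\bf state} is a cut word with
$|LR|\le d$ together with a noise such that $I(L:R)$ and $a(R)$ are
finite. With $W:=LR$ and $s:=|L|$ we put
$$
J:=H(s|W)-\varepsilon(c+2)\,I(L:R)-\psi(a(R))
-\varepsilon\big(h(P)-h(\xi)\big).
$$
By Lemma \ref{LemAsym} $(iv)$ we have $J\le H(s|W)\le\log d$. Let $J^*$
be the supremum of $J$ over all states. It suffices to prove $J^*\le96$,
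so we assume $J^*>96$.

We will use the following {\bf conditioning principle}. Let $\Theta$ be
a random variable such that $(L,R)$ and $\xi$ are conditionally
independent given $\Theta$. Condition each of the five quantities
occurring in $J$ on $\Theta$. If they are finite, the resulting value
is at most $J^*$. Indeed, almost all conditional distributions are
states, and $\psi$ is concave.

\step{1} There is a random word $W$ with random cuts
$0<s_1<s_2<s_3<|W|$, conditionally independent given $W$, and an
independent noise $\xi$, such that the following holds. Write
$W=L_jR_j$ with $|L_j|=s_j$, let $J_j$ be the value of the state
$(L_j,R_j,\xi)$, and let $a_j:=a(R_j)$. Then
\begin{equation}\label{EqThreeCuts}
J_j\ge J^*-48,\qquad 1+\varepsilon a_j\le C_1(1+\varepsilon a_3),
\qquad j=1,2,3,
\end{equation}
where $C_1$ is an absolute constant, independent of $c$ and
$\varepsilon$.

\medskip
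Take a state with $J\ge J^*-1$. Let $\Theta$ be a random variable with
at most four values such that $(L,R,\Theta)$ is independent of $\xi$.
Denote by $p_\theta$ the probability of $\Theta=\theta$, by $J_\theta$
and $a_\theta$ the values for the conditioned state, and let
$\bar a:=\sum p_\theta a_\theta$. Conditioning on $\Theta$ changes
$H(s|W)$, $I(L:R)$ and $a(R)$ by at most $\log4$, and it does not
increase $h(P)$. Since $1+\varepsilon(2c+3)\le2$, we get
$$
J\le\sum_\theta p_\theta J_\theta+2\log4+\sum_\theta p_\theta\log x_\theta,
\qquad x_\theta:=\frac{1+\varepsilon a_\theta}{1+\varepsilon\bar a}.
$$
As $\sum p_\theta x_\theta=1$ and $1+2\log 4<4$, this gives
\begin{equation}\label{EqMixture}
\sum_\theta p_\theta(J^*-J_\theta)
+\sum_\theta p_\theta(x_\theta-1-\log x_\theta)\le4,
\end{equation}
and all summands are non-negative.

Call a word $w$ heavy if some value of $s$ has probability greater than
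$1/12$ given $W=w$, and light otherwise. Suppose that $W$ is heavy with
probability at least $1/2$. Let $\Theta=1$ if $W$ is heavy and $s$ is the
first of its most likely values, and $\Theta=0$ otherwise. Then
$p_1\ge1/24$ and $J_1\le H(s|W,\Theta=1)=0$, so (\ref{EqMixture}) gives
$J^*\le96$, which we excluded.

Hence $W$ is light with probability at least $1/2$. For a light word we
choose, greedily from the left, three consecutive intervals of values of
$s$, each of conditional probability between $1/6$ and $1/4$. If $s$
lies in the $j$-th interval, we toss a coin and on success put
$\Theta=j$; the coin is chosen such that $\Theta=j$ has probability
exactly $1/6$ given $W$. In all other cases $\Theta=0$. Then
$p_j\ge1/12$ for $j=1,2,3$, and the law of $W$ given $\Theta=j$ does not
depend on $j$. So the three conditioned states can be realised with the
same $W$ and conditionally independent cuts. By (\ref{EqMixture}),
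$J^*-J_j\le48$ and $x_j-1-\log x_j\le48$. The latter confines $x_j$ to a
fixed compact subset of $(0,\infty)$, and (\ref{EqThreeCuts}) follows.

From now on $c:=C_1+1$, and all constants implied by $O(\cdot)$ are
absolute.

\step{2} We bound the information that the places of the cuts carry
about distant parts of the word.

\medskip
Put $H_j:=H(s_j|W)$ and $I_j:=I(L_j:R_j)$. For $i<j$ let $W_{ij}$ be the
subword between the cuts $s_i$ and $s_j$, and let $t_{ij}:=s_j-s_i$ be
its length. Thus $L_j=L_iW_{ij}$ and $R_i=W_{ij}R_j$. Define
$$
l_{ij}:=H(s_i|L_j)-H_i,\qquad r_{ij}:=H(t_{ij}|R_i+\xi)-H_j,
$$
and let $e$ be the largest of these six numbers. Given $W$, $\xi$ and
the other two cuts, $s_j$ still has entropy $H_j$. Therefore
$l_{ij},r_{ij}\ge0$, and we have two rules:
\begin{itemize}
\item[(L)] $I(s_i:Z|Z')\le e$ if $Z,Z'$ are functions of
$(W,\xi,(s_k)_{k\ne i})$ and $Z'$ determines $L_j$;
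\item[(R)] $I(t_{ij}:Z|Z')\le e$ if $Z,Z'$ are functions of
$(W,\xi,(s_k)_{k\ne j})$ and $Z'$ determines $R_i+\xi$ or $R_i$.
\end{itemize}
For the last case note that
$H(t_{ij}|R_i)=H(t_{ij}|R_i,\xi)\le H(t_{ij}|R_i+\xi)$.

Compare the cut word $(L_i,W_{ij})$ with $(L_i,R_i)$. Its cut has
conditional entropy $H_i+l_{ij}$, and $P$ is unchanged. Since $W_{ij}$
is the initial segment of $R_i$ of length $t_{ij}$, rule (R) gives
$I(L_i:W_{ij})\le I_i+e$ and $a(W_{ij})\le a_i+e$. The value of this
state is at most $J^*\le J_i+48$, so by (\ref{EqSlope})
\begin{equation}\label{EqTruncate}
l_{ij}+\varepsilon\,|a_i-a(W_{ij})|=O(1+\varepsilon e).
\end{equation}

Next let $\xi'$ be an independent copy of $\xi$, and compare
$(W_{ij}+\xi',R_j+\xi')$ with $(L_j,R_j)$. Its cut has conditional
entropy $H_j+r_{ij}$. Rule (L) gives
$I(W_{ij}:R_j)\le I(L_j,s_i:R_j)\le I_j+e$. By Lemma \ref{LemAsym} the
mutual information of the new halves is at most $I_j+e+a_j$, the
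quantity $a$ does not increase, and $h(P)$ increases by at most $a_j$.
Hence
$$
r_{ij}=O(1+\varepsilon e+\varepsilon a_j).
$$
Together with (\ref{EqTruncate}) and (\ref{EqThreeCuts}) this shows
$e=O(1+\varepsilon e+\varepsilon a_3)$. For small $\varepsilon$ we
conclude
\begin{equation}\label{EqLeak}
e=O(1+\varepsilon a_3).
\end{equation}
We abbreviate $\Delta:=1+\varepsilon e$, $X:=W_{12}$ and $Y:=R_3$. The
words $X$ and $Y$ are separated by the gap $W_{23}$.

\step{3} $\varepsilon\,I(X:Y)=O(\Delta)$.

\medskip
We apply the conditioning principle to $(W_{23},R_3)$ with $\Theta=L_2$
and compare with $(L_3,R_3)$. Let $g:=I(L_2:R_3)$, which is at most
$I_3+e$ by (L). The conditional entropy of the cut is
$H(t_{23}|R_2,L_2)=H_3$, and $h(P)$ does not increase. Moreover
$$
I(W_{23}:R_3|L_2)=I(L_3,s_2:R_3)-g\le I_3+e-g,\qquad
a(R_3|L_2)\le a_3+g.
$$
Therefore $\varepsilon(c+2)(g-e)-\varepsilon(c+1)g\le48$, i.e.\
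$\varepsilon g=O(\Delta)$. The claim follows, because
$I(X:Y)\le I(L_2,s_1:R_3)\le g+e$ by (L).

\step{4} $\varepsilon a_3=O(1)$.

\medskip
Let $X'$ be drawn from the conditional law of $X$ given $Y$,
conditionally independently of everything else, and put
$\Theta:=(Y,X'+\xi)$. Given $Y$, the pair $(X',\xi)$ is independent of
$(L_1,X)$. So the conditioning principle applies to the cut word
$(L_1,X)$ and $\Theta$, and we compare with $(L_1,R_1)$.

The conditional entropy of the cut is $H(s_1|L_2,Y)\ge H_1$, and $h(P)$
does not increase. The pair $(X,Y)$ is cut out of $R_1$ by $t_{12}$ and
$t_{13}$, so two applications of (R) give
$$
I(L_1:X|\Theta)=I(L_1:X|Y)\le I(L_1:X,Y)\le I_1+2e,
\qquad a(X,Y)\le a_1+2e.
$$
By Lemma \ref{LemAsym} $(i)$, (\ref{EqTruncate}) and Step 3 we have
$a(X|Y)=a_1+O(\Delta/\varepsilon)$, and so
$$
h(\xi|\Theta)=h(\xi)-a(X|Y)=h(\xi)-a_1+O(\Delta/\varepsilon).
$$
It remains to estimate
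$a_\Theta:=I(\xi:X+\xi|\Theta)=a(X,X'|Y)-a(X|Y)$. The words $X+\xi$ and
$X'+\xi$ are conditionally independent given $(\xi,Y+\xi)$. Hence
$$
a(X,X')\le a(X,X',Y)\le a(Y)+2I(\xi:X+\xi|Y+\xi)=2a(X,Y)-a_3.
$$
In the same way $I(X,X':Y)\le2I(X:Y)$, and Lemma \ref{LemAsym} $(i)$
yields
$$
a_\Theta\le 2a(X,Y)-a_3+2I(X:Y)-a(X|Y)\le a_1-a_3+O(\Delta/\varepsilon).
$$
By (\ref{EqSlope}),
$\psi(a_1)-\psi(a_\Theta)\ge c\,\varepsilon a_3-O(\Delta)$. The
conditioned value exceeds $J_1$ by at most $48$, so
$$
c\,\varepsilon a_3\le\varepsilon a_1+O(\Delta)
\le C_1\varepsilon a_3+O(\Delta).
$$
Since $c=C_1+1$, this and (\ref{EqLeak}) give
$\varepsilon a_3=O(1+\varepsilon(1+\varepsilon a_3))$. We now fix
$\varepsilon$ so small that the claim follows.

\step{5} The contradiction.

\medskip
In the state $(L_3,R_3,\xi)$ replace $\xi$ by $\xi+\xi'$. By the entropy
power inequality, $h(\xi)$ increases by at least $\frac n2\log2$. By Lemma
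\ref{LemAsym} $(iii)$, $a_3$ at most doubles. Hence
$$
\varepsilon\,\tfrac n2\log2\le48+\varepsilon(c+1)a_3=O(1).
$$
As $\varepsilon$ is an absolute constant, this is false for all large
$n$.
\end{pf}

We need the inequality in a form that involves $a(LR)$ instead of
$a(R)$.

\begin{cor}\label{CorCut}
Let $n\ge n_0$, and let $\xi$ be uniformly distributed on $[0,1]^n$.
Then every cut word satisfies
$$
H\big(|L|\ \big|\ LR\big)\le
96+\tfrac13\big(I(L:R)+a(LR)+h(P+\xi)+n\big).
$$
\end{cor}

\begin{pf}
Let $W:=LR$, $s:=|L|$ and $r:=H(s|W+\xi)-H(s|W)=I(\xi:s|W+\xi)\ge0$. Then
$a(R)\le I(\xi:W+\xi,s)=a(W)+r$. We apply Theorem \ref{ThmCut} to
$(L+\xi',R+\xi')$. Its cut has conditional entropy $H(s|W)+r$, and its
halves have mutual information at most $I(L:R)+a(W)+r$. Furthermore
$a(R+\xi')\le I(\xi:\xi+\xi')\le n\log2$ and $h(P+\xi')\ge h(\xi)=0$.
\end{pf}

\subsection{Bogoliubov Models and their Slow Projections}\label{SecModels}

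For the rest of the paper we fix $m\ge m_0:=3n_0$ and put
$$
n:=n_0,\qquad G:={\rm SL}_2(\R)^n\times\R^{m-3n},\qquad K:={\rm SO}(2)^n.
$$
We identify the Lie algebra of $G$ with $\R^m$ as a vector space. Haar
measure is normalised to have density $1$ at the identity in exponential
coordinates.

We use the alphabet $\sA:=G\times\N$, on which $G$ acts by left
translation. The group $\R^n$ acts through the upper triangular unipotent
matrices in ${\rm SL}_2(\R)^n$. The position of a letter with components
$g_1,\dots,g_n\in{\rm SL}_2(\R)$ is
$({\rm Re}(g_1\cdot i),\dots,{\rm Re}(g_n\cdot i))$, where
${\rm SL}_2(\R)$ acts on the upper half plane. Haar measure and counting
measure define a $G$-invariant measure on $\sW$, in which the empty word
has mass one. The next lemma is the reason for our choice of $G$.

\begin{lem}\label{LemPosition}
Let $P$ be the position of a random letter with $K$-invariant law, and
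let $\xi$ be independent of it and uniform on $[0,1]^n$. Then $h(P+\xi)$
is bounded above by a constant depending only on $n$.
\end{lem}

\begin{pf}
A random point $z$ of the upper half plane with ${\rm SO}(2)$-invariant
law lies on a geodesic ray from $i$ with uniformly distributed
direction. The endpoint $\zeta$ of this ray has the Cauchy distribution.
The real part is monotone along the ray, so
$|{\rm Re}\,z|\le|\zeta|$. Comparison with the product of $n$ Cauchy
densities gives
$h(P+\xi)\le n\,\E\log\big(\pi(1+(1+|\zeta|)^2)\big)<\infty$.
\end{pf}

For a real Hilbert space $\HH$ let $\Phi(\HH)$ be Voiculescu's free
Gaussian algebra \cite{VDN}. It is generated by the operators
$\ell(\eta)+\ell(\eta)^*$, $\eta\in\HH$, where $\ell(\eta)$ is the
creation operator on the full Fock space $\mathcal F(\HH)$ of the
complexification of $\HH$. The vacuum vector $\Omega$ defines a faithful
trace $\tau$. Orthogonal transformations of $\HH$ act by trace
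preserving automorphisms.

\begin{defi}
Let $\HH$ be an orthogonal representation of $G$ isomorphic to
$L^2_\R(\sA)$, and let $\K$ be any separable continuous unitary
representation of $G$. The algebra
$$
\M:=\Phi(\HH)\wot B(\K)
$$
with the trace $\Tr:=\tau\otimes{\rm tr}$ and the diagonal action
$\sigma$ of $G$ is called a {\bf model}.
\end{defi}

The map $x\mapsto x\Omega$ identifies $L^2(\Phi(\HH))$ with $L^2(\sW)$.
So $x\in L^2(\M)$ is a square integrable function on $\sW$ with values in
the Hilbert--Schmidt operators ${\rm HS}(\K)$. We denote its pointwise
Hilbert--Schmidt norm by $[x]\in L^2(\sW)$. Then
$[\sigma_g(x)](w)=[x](g^{-1}w)$. For $\varphi:\sW\to[0,\infty)$ let
$$
Q(\varphi):=\int_{\sW^3}\varphi(\overline{w_1}w_2)\,
\varphi(\overline{w_2}w_3)\,\varphi(\overline{w_3}w_1)\ dw_1dw_2dw_3.
$$

\begin{lem}\label{LemTripod}
Every positive $y\in\M\cap L^2(\M)$ satisfies $\Tr(y^3)\le Q([y])$.
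\end{lem}

\begin{pf}
Compression by a finite rank projection of $B(\K)$ decreases $[y]$, so we
may assume that $\K$ is finite dimensional; the action plays no role
here. Square integrable functions supported on words of bounded length
are bounded operators, and they multiply by the rule
$$
(x_1x_2)(w)=\sum_{w=w'w''}\int_\sW x_1(w'z)\,x_2(\overline zw'')\,dz
$$
\cite[Sec.~5.3]{BS}. So for three of them $\Tr(x_1x_2x_3)$ is the
integral of
${\rm tr}\big(x_1(\overline{w_1}w_2)x_2(\overline{w_2}w_3)
x_3(\overline{w_3}w_1)\big)$. If $y_d$ is the restriction of $y$ to
words of length at most $d$, it follows that
$|\Tr(y_dy_dy_{d'})|\le Q([y])$. Now let first $d$ and then $d'$ tend to
infinity.
\end{pf}

In the following proof we pass from the trilinear form $Q$ to entropies,
as in the duality for Brascamp--Lieb inequalities \cite{CC}.

\begin{thm}\label{ThmSmoothing}
Let $U\subset G$ be a compact neighbourhood of the identity. There is a
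constant $C_U$ such that for every model $\M$ and every positive
$x\in\M\cap L^2(\M)$
$$
\Big\|\frac1{|U|}\int_U\sigma_g(x)\,dg\Big\|_3\le C_U\|x\|_2.
$$
\end{thm}

\begin{pf}
Let $\|x\|_2=1$, and let $y$ be the average in question. The letter $C$
denotes constants that depend only on $G$ and $U$. For a compact set
$B\subset G$ of positive measure,
$$
f_B(w):=\frac1{|B|}\int_B[x](g^{-1}w)^2\,dg
$$
is the density of a probability measure $\mu_B$ on $\sW$. We take
$B:=KU$, so that $f_B$ is $K$-invariant. The Cauchy--Schwarz inequality
gives $[y]^2\le Cf_B$. By Lemma \ref{LemTripod} and monotone convergence
it suffices to bound $Q(\varphi)$, where $\varphi\le\sqrt{f_B}$ is
bounded, $K$-invariant, and supported on words of bounded length with
letters in a compact set.

Let $\xi$ be uniform on $[0,1]^n\subset G$ and $B':=[0,1]^n\cdot B$. The
translate of $\mu_B$ by any value of $\xi$ is at most $C\mu_{B'}$. Hence
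every random word $W$ satisfies
\begin{equation}\label{EqAsymRel}
a(W)\le\int_{[0,1]^n}D(W+t\,\|\,\mu_{B'})\,dt\le D(W\|\mu_B)+C.
\end{equation}

Assume $Q(\varphi)>0$. Let $(A_1,A_2,A_3)$ be random words whose joint
density is the integrand of $Q(\varphi)$ divided by $Q(\varphi)$. This
law is $K$-invariant. It has a bounded density on a set of finite
measure, so all entropies below are finite. With indices modulo $3$, put
$W_i:=\overline{A_i}A_{i+1}$ and
$$
H_i:=H\big(|A_i|\ \big|\ W_i\big),\qquad I_i:=I(A_i:A_{i+1}),\qquad
D_i:=D(W_i\|\mu_B).
$$
Then $h(A_i,A_{i+1})=h(W_i)+H_i$ and
$2\,\E\log\varphi(W_i)\le\E\log f_B(W_i)=-h(W_i)-D_i$. Therefore
\begin{equation}\label{EqDuality}
2\log Q(\varphi)=2h(A_1,A_2,A_3)+2\sum_i\E\log\varphi(W_i)
\le\sum_i(H_i-D_i)-T,
\end{equation}
where $T:=\sum_ih(A_i,A_{i+1})-2h(A_1,A_2,A_3)$. We have
$$
T=I(A_1:A_2)+I(A_1:A_3|A_2)+I(A_2:A_3|A_1)\ge I_1,
$$
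and by symmetry $T\ge\frac13\sum_iI_i$.

If $A_i$ or $A_{i+1}$ is empty, the cut is one of the two ends of $W_i$.
Conditioned on the complementary event, whose probability we call $t$,
the pair $(\overline{A_i},A_{i+1})$ is a cut word with $K$-invariant law.
Let $H_i',I_i',D_i'$ be the conditioned quantities (zero if $t=0$). Then
$$
H_i\le tH_i'+\log3,\qquad tI_i'\le I_i+\log2,\qquad tD_i'\le D_i+\log2.
$$
Corollary \ref{CorCut}, Lemma \ref{LemPosition} and (\ref{EqAsymRel})
give $H_i'\le\frac13(I_i'+D_i')+C$. Hence $H_i\le\frac13(I_i+D_i)+C$, and
the right side of (\ref{EqDuality}) is bounded by a constant.
\end{pf}

For $k=1,2,\dots$ and $X\in\R^m$ we write
$\sigma^k_X:=\sigma_{\exp(X/k)}$.

\begin{defi}
A non-zero projection $p$ of finite trace in a model is {\bf $k$-slow}
if $\|\sigma^k_X(p)-p\|_2\le\frac12\|p\|_2$ for all $|X|\le1$. By $r_k$
we denote the infimum of $\Tr(p)$ over all $k$-slow projections in all
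models.
\end{defi}

\begin{cor}\label{CorRank}
$0<r_k\le1$ for all $k$.
\end{cor}

\begin{pf}
For $\K=\C$ the projection $1$ is $k$-slow. If $p$ is $k$-slow, its
average $y$ over $U:=\{\exp(X/k):|X|\le1\}$ satisfies
$$
\tfrac12\Tr(p)\le\Tr(yp)\le\|y\|_3\Tr(p)^{2/3}\le C_U\Tr(p)^{7/6},
$$
so $\Tr(p)\ge(2C_U)^{-6}$.
\end{pf}

\section{Non-Vanishing Cohomology}

So far we have obtained a lower bound for the traces of slow projections
of the non-amenable group $G$. We now turn it into a statement about
$\R^m$. No information on the size of $r_k$ is needed beyond Corollary
\ref{CorRank}.

\subsection{The Limit Algebra}\label{SecLimit}

Fix a free ultrafilter $\UU$ on $\N$. Let
$\M_k=\Phi(\HH_k)\wot B(\K_k)$ be a sequence of models. We give $\M_k$
the trace
$$
\Tr_k:=r_k^{-1}\Tr,
$$
and from now on all $2$-norms in $\M_k$ refer to $\Tr_k$.

\begin{defi}
A sequence $x_k\in\M_k$ is {\bf admissible} if
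\begin{itemize}
\item[$(i)$] $x_k\in\Phi(\HH_k)\otimes B(E_k)$ for a finite dimensional
subspace $E_k\subset\K_k$;
\item[$(ii)$] the norms $\|x_k\|$ and the values of $\Tr_k$ on the
support projections of the $x_k$ are bounded;
\item[$(iii)$] $\lim_{\delta\to0}\lim_\UU\sup_{|X|\le\delta}
\|\sigma^k_X(x_k)-x_k\|_2=0$.
\end{itemize}
\end{defi}

The admissible sequences form a $*$-algebra. Let $\fA$ be its quotient by
the sequences with $\lim_\UU\|x_k\|_2=0$. By $(ii)$ and polynomial
approximation, continuous functions vanishing at $0$ can be applied
termwise to self-adjoint elements. For $F(t):=\min(1,t/\delta^2)$ we have
$\|x_k-x_kF(x_k^*x_k)\|\le\delta$, so products are dense in $\fA$. Thus
$\fA$ is a Hilbert algebra for the inner product
$\lim_\UU\Tr_k(y_k^*x_k)$. We call its left von Neumann algebra
$(\M_\infty,\Tr)$ the {\bf limit algebra}. The same approximation shows
that each $x\in\fA$ has support of finite trace and that
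$\Tr(x)=\lim_\UU\Tr_k(x_k)$.

For $X,Y$ in a bounded set and large $k$ we have
$$
\exp(X/k)\exp(Y/k)=\exp((X+Y)/k)\exp(Z/k),\qquad |Z|=O(1/k).
$$
Together with $(iii)$ this shows that $\beta_X(x):=(\sigma^k_X(x_k))_k$
defines an action of the {\it abelian} group $\R^m$ on $\fA$ with
$2$-norm continuous orbits. It extends to a trace preserving action on
$\M_\infty$. By equicontinuity,
\begin{equation}\label{EqUniform}
\sup_{|X|\le1}\|\beta_X(x)-x\|_2
=\lim_\UU\sup_{|X|\le1}\|\sigma^k_X(x_k)-x_k\|_2.
\end{equation}

We denote left regular representations by $\lambda$. For
$f\in C_c(\R^m)$ and large $k$ define $f_k\in L^2(G)$ by
$f_k(\exp(X/k)):=k^{m/2}f(X)$ on a fixed exponential chart and by zero
outside. Then $\langle f_k,f'_k\rangle\to\langle f,f'\rangle$, and
$\|\lambda_{\exp(X/k)}f_k-(\lambda_Xf)_k\|\to0$ uniformly for bounded
$X$. Let $\mathfrak F$ be the span of the rank one operators
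$|f\rangle\langle f'|$ with $f,f'\in C_c(\R^m)$. It follows that
\begin{equation}\label{EqTensor}
x\otimes|f\rangle\langle f'|\longmapsto
\big(x_k\otimes|f_k\rangle\langle f'_k|\big)_k
\end{equation}
defines a $2$-norm preserving $*$-homomorphism from the algebraic tensor
product $\fA\otimes\mathfrak F$ to the Hilbert algebra of the sequence of
models $\M_k\wot B(L^2(G))$. It is equivariant for the action
$$
\tilde\beta_X:=\beta_X\otimes\Ad\lambda_X.
$$

\begin{prop}\label{PropNoSmall}
Let $\M_\infty$ be the limit algebra of any sequence of models. If
$p\in\M_\infty\wot B(L^2(\R^m))$ is a projection of finite trace with
$$
\sup_{|X|\le1}\|\tilde\beta_X(p)-p\|_2<\tfrac12\|p\|_2,
$$
then $\Tr(p)\ge1$.
\end{prop}

\begin{pf}
Choose a self-adjoint $x\in\fA\otimes\mathfrak F$ with
$\|x-p\|_2\le\delta$, and let $(x_k)$ be a self-adjoint representative
of its image under (\ref{EqTensor}). Let $p_k$ be the spectral projection
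of $x_k$ for $[\frac12,\infty)$. The function $F(t):=\min(|t|,|t-1|)$ is
$1$-Lipschitz and $F(p)=0$, so
$$
\lim_\UU\|x_k-p_k\|_2=\lim_\UU\|F(x_k)\|_2=\|F(x)\|_2\le\delta.
$$
If $\delta$ is small, (\ref{EqUniform}) shows that $p_k$ is $k$-slow for
$\UU$-almost all $k$. Then $\Tr_k(p_k)\ge1$ by the definition of $r_k$.
Hence $\|p\|_2\ge1-2\delta$.
\end{pf}

The rescaling by $r_k$ is exactly what keeps the limit from being zero.

\begin{lem}\label{LemNonzero}
There is a sequence of models with $\fA\ne0$.
\end{lem}

\begin{pf}
Choose models $\M_k$ with $k$-slow projections $p_k$ such that
$1\le\Tr_k(p_k)\le2$. Let $f\in C_c(\R^m)$ be non-zero and supported in
the unit ball, and put
$$
y_k:=\|f_k\|^{-2}\int_G|f_k(g)|^2\,\sigma_g(p_k)\,dg.
$$
Then $0\le y_k\le1$, $\Tr_k(y_k)=\|p_k\|_2^2$ and
$\|y_k\|_2\ge\frac12\|p_k\|_2$. Condition $(iii)$ holds for $(y_k)$,
because translation by $\exp(X/k)$ moves $|f_k|^2$ little in $L^1(G)$ if
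$X$ is small. It also holds for $x_k:=(y_k-\frac1{16})^+$, and the
support of $x_k$ has trace at most $32$. From
$\|y_k-x_k\|_2^2\le\frac1{16}\Tr_k(y_k)$ we get
$\|x_k\|_2\ge\frac14\|p_k\|_2\ge\frac14$. Finally we compress $x_k$ by a
finite rank projection of $B(\K_k)$ with an error of at most $1/k$ in
$2$-norm. This preserves $(ii)$ and $(iii)$ and achieves $(i)$.
\end{pf}

\subsection{Semicircular Elements and the Algebra $N$}\label{SecSemicircular}

Let $\Lambda$ be a second countable locally compact group and
$\Gamma:=\R^m\times\Lambda$. We start from the models of Lemma
\ref{LemNonzero} and a non-zero element $x$ of their Hilbert algebra, and
we enlarge the models by setting
$$
\K'_k:=\K_k\otimes L^2(G)\otimes L^2(\Lambda),\qquad
\HH'_k:=\HH_k\oplus\bigoplus_{i\ge0}
L^2_\R(G)\otimes{\rm HS}(\K'_k)_{\rm sa}.
$$
The group $G$ acts diagonally, trivially on $L^2(\Lambda)$ and by
conjugation on the self-adjoint Hilbert--Schmidt operators. By Fell's
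absorption principle $\HH'_k\cong L^2_\R(\sA)$, so
$\Phi(\HH'_k)\wot B(\K'_k)$ is again a model. {\it From now on $\fA$ and
$\M_\infty$ refer to these enlarged models.}

The regular representation of $\Lambda$ induces actions on $\K'_k$ and
$\HH'_k$ that commute with $G$. So $\beta$ extends to an action of
$\Gamma$, as an abstract group, on $\fA$ and $\M_\infty$. Let
$\fA_i\subset\fA$ be the invariant $*$-subalgebra given by the sequences
in $\Phi(\HH_k^{(i)})\wot B(\K'_k)$, where $\HH_k^{(i)}$ is $\HH'_k$
without the summand of index $i$.

\begin{lem}\label{LemSemicircular}
For each $i\ge0$ there is a bilinear map $\fA_i\times\fA_i\to\fA$,
written $(a,b)\mapsto aS_ib$, with the following properties.
\begin{itemize}
\item[\rm(S1)] $a'(aS_ib)b'=(a'a)S_i(bb')$, $(aS_ib)^*=b^*S_ia^*$,
$\beta_g(aS_ib)=\beta_g(a)S_i\beta_g(b)$ for $g\in\Gamma$, and
$\|aS_ib\|\le\|a\|_2\|b\|+\|a\|\|b\|_2$.
\item[\rm(S2)] $aS_ib$ is orthogonal to $\fA_i$, and
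$\Tr\big((aS_ib)(a'S_ib')\big)=\Tr(ba')\Tr(b'a)$.
\item[\rm(S3)] For a finite sum $z=\sum_la_lS_ia_l^*$ put
$\Psi(y):=\sum_{l,l'}\Tr(a_l^*ya_{l'})\,a_la_{l'}^*$ and
$$
e_0:=1,\qquad e_1:=0,\qquad e_j:=\sum_{t=0}^{j-2}\Psi(e_t)\,e_{j-2-t}.
$$
Then $\Tr(z^j)=\Tr(e_j)$ for $j\ge2$.
\end{itemize}
\end{lem}

\begin{pf}
Fix a unit vector $\eta\in L^2_\R(G)$, the same for all $k$. For a finite
dimensional subspace $E\subset\K'_k$ with matrix units $e_{\mu\nu}$ let
$$
\LL_E:=r_k^{-1/2}\sum_{\mu,\nu}\ell(\eta\otimes e_{\nu\mu})\otimes
e_{\mu\nu},\qquad S_E(\eta):=\LL_E+\LL_E^*,
$$
where $\eta\otimes e_{\nu\mu}$ lies in the complexification of the
summand of index $i$. Then $S_E(\eta)\in\Phi(\HH'_k)\otimes B(E)$. The
sum $\sum e_{\nu\mu}\otimes e_{\mu\nu}$ is the flip of $E\otimes E$, so
$S_E(\eta)$ does not depend on the basis, and
$(g,t)\in G\times\Lambda$ carries it to $S_{(g,t)E}(\lambda_g\eta)$. For
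$E\subset E'$ it is the compression of $S_{E'}(\eta)$. So we can define
$$
(aS_ib)_k:=a_k\,S_E(\eta)\,b_k
$$
with any sufficiently large $E$.

For $\zeta,\zeta'$ orthogonal to $\HH_k^{(i)}$ and
$y\in\Phi(\HH_k^{(i)})$ one has
$\ell(\zeta)^*y\,\ell(\zeta')=\langle\zeta',\zeta\rangle\tau(y)$. Hence
\begin{equation}\label{EqToeplitz}
\LL_E^*\,y\,\LL_E=\Tr_k(y)\,1_E,\qquad
y\in\Phi(\HH_k^{(i)})\otimes B(E).
\end{equation}
In particular $\|a_k\LL_E\|=\|a_k\|_2$, which gives the norm estimate.
The subspace $\mathcal F(\HH_k^{(i)})\otimes E$ is invariant under all
these $y$, is annihilated by $\LL_E^*$, and contains the vectors
$\Omega\otimes E$ that compute the trace. So the trace of a product is
found by substituting $S_E=\LL_E+\LL_E^*$, applying (\ref{EqToeplitz}) as
long as possible, and discarding all terms in which some $\LL_E$ or
$\LL_E^*$ remains. This gives (S2) for each $k$. It also gives (S3),
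because $z=T+T^*$ with $T=\sum a_l\LL_Ea_l^*$ and $T^*yT=\Psi(y)$; the
index $t$ counts the factors between the first $T^*$ and the $T$ with
which it is contracted.

The same computation shows
$\|a_kS_E(\eta')b_k\|_2=\|a_k\|_2\|\eta'\|\|b_k\|_2$ for any
$\eta'\in L^2_\R(G)$. Since $\|\lambda_{\exp(X/k)}\eta-\eta\|\to0$
uniformly for bounded $X$, the sequence $aS_ib$ is admissible, its class
depends only on the classes of $a$ and $b$, and it is equivariant. All
identities pass to the limit.
\end{pf}

Let $\fB_0\subset\bigcap_i\fA_i$ be the $*$-algebra generated by the
elements $\beta_X(x)\otimes F\otimes F'$, where $X\in\R^m$,
$F\in\mathfrak F$, and $F'$ is a finite rank operator on $L^2(\Lambda)$;
here we use (\ref{EqTensor}). For $i\ge1$ let $\fB_i$ be generated by
$\fB_{i-1}$ and all $aS_ib$ with $a,b\in\fB_{i-1}$. We define
$$
\fB:=\bigcup_{i}\fB_i,\qquad
N:=\textrm{the weak closure of }\fB\textrm{ in }\M_\infty.
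$$
By induction, using $\|aS_ib\|_2=\|a\|_2\|b\|_2$, each $\fB_i$ is
$\Gamma$-invariant and separable in $2$-norm, and its elements have
$2$-norm continuous $\Gamma$-orbits. So $N$ is a semifinite von Neumann
algebra with separable predual, and $\beta$ is a continuous, trace
preserving action of $\Gamma$ on $N$. The action is faithful because of
the tensor factors $F$ and $F'$.

We have kept $S_0$ in reserve, so $\fB\subset\fA_0$. By (S2),
$|a\rangle\langle b|\mapsto aS_0b^*$ extends to an isometry
\begin{equation}\label{EqIsometry}
\mathsf s:{\rm HS}(L^2(N))\to L^2(\M_\infty).
\end{equation}
Every element of $N\cap L^2(N)$ is the $2$-norm limit of a bounded
sequence in $\fB$. Hence (S1), (S2) and (S3) remain true for $S_0$ with
$N\cap L^2(N)$ in place of $\fA_0$.

\subsection{Strict Outerness}\label{SecOuter}

Infinitely many independent copies tend to make a faithful action
strictly outer, as in the constructions of Vaes \cite{Va}. Here that
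role is played by $S_1,S_2,\dots$

\begin{lem}\label{LemAverage}
For $a,b,a',b'\in\fB$ and $y\in N$ we have, as $i\to\infty$,
\begin{itemize}
\item[$(i)$] $(aS_ib)\,y\,(a'S_ib')\to\Tr(bya')\,ab'$ weakly;
\item[$(ii)$] $\langle y\,(aS_ib),a'S_ib'\rangle\to
\langle ya,a'\rangle\langle b,b'\rangle$.
\end{itemize}
\end{lem}

\begin{pf}
The sequence in $(i)$ is bounded, so it suffices to test it against
elements of $\fB$. For $y\in\fB$ both sides then agree for large $i$, by
(S2). The left support of $a'S_ib'$ lies under the left support $e$ of
$a'$, which has finite trace. So replacing $y$ by $y'$ causes an error
$O(\|(y-y')e\|_2)$, uniformly in $i$, and $(i)$ follows from the strong
density of $\fB$. We obtain $(ii)$ by applying $(i)$ to
$(b'^*S_ia'^*)\,y\,(aS_ib)$ and testing against the right support of $b$.
\end{pf}

\begin{prop}\label{PropOuter}
$N'\cap(N\rtimes_\beta\Gamma)=\C$. In particular $N$ is a factor.
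\end{prop}

\begin{pf}
The crossed product is generated in $N\wot B(L^2(\Gamma))$ by
$1\otimes\lambda(\Gamma)$ and the multiplication operators
$\iota(y):g\mapsto\beta_{g^{-1}}(y)$. Let $z$ be an element of it that
commutes with $\iota(N)$. For $b\in L^2(N)$ define
$$
V_b:L^2(\Gamma)\to L^2(N)\otimes L^2(\Gamma),\qquad
(V_bf)(g):=f(g)\,\beta_{g^{-1}}(b),
$$
so that $\iota(y)V_b=V_{yb}$. Fix $a\in\fB$ with $\|a\|_2=1$, and let
$b=b_1b_2$ and $b'=b_1'b_2'$ be products of elements of $\fB$. We compute
the weak limit of $T_i:=V_{aS_ib'}^*\,z\,V_{aS_ib}$ in two ways.

Firstly, since $z$ commutes with $\iota(N)$, Lemma \ref{LemAverage} $(i)$
gives
$$
T_i=V_{b_2'}^*\,z\,\iota\big((b_1'^*S_ia^*)(aS_ib_1)\big)V_{b_2}
\longrightarrow V_{b_2'}^*\,z\,\iota(b_1'^*b_1)V_{b_2}=V_{b'}^*zV_b.
$$

Secondly, choose $j$ with $a,b,b'\in\fB_j$, and let $\mathcal E$ be the
closure of $\fB_j$ in $L^2(N)$. For $i>j$ the map
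$y\otimes y'\otimes f\mapsto yS_iy'\otimes f$ extends to an isometry
$$
J_i:\mathcal E\otimes\mathcal E\otimes L^2(\Gamma)\to
L^2(N)\otimes L^2(\Gamma).
$$
Lemma \ref{LemAverage} $(ii)$, applied to the slices of $z$, shows that
$\langle zJ_i\zeta,J_i\zeta'\rangle\to\langle z_{13}\zeta,\zeta'\rangle$
for elementary tensors, hence for all $\zeta,\zeta'$. Here $z_{13}$ acts
on the first and the third tensor factor. By equivariance
$V_{aS_ib}f=J_i\zeta$, where
$\zeta(g)=f(g)\,\beta_{g^{-1}}(a)\otimes\beta_{g^{-1}}(b)$ does not
depend on $i$. It follows that
$$
T_i\longrightarrow V_{b'}^*\,(1\otimes V_a^*zV_a)\,V_b.
$$

The ranges of the operators $V_b$ span a dense subspace, so
$z=1\otimes z_0$ with $z_0:=V_a^*zV_a$. Now $z_0$ commutes with
multiplication by the functions $g\mapsto\varphi(\beta_{g^{-1}}(y))$,
$\varphi\in N_*$, $y\in N$. As $\beta$ is faithful, these continuous
functions separate points and generate $L^\infty(\Gamma)$. Hence
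$z_0\in L^\infty(\Gamma)$. Finally, the crossed product is fixed by
$\beta_g\otimes\Ad\rho_g$, where $\rho$ is the right regular
representation. So $z_0$ is translation invariant, i.e.\ a scalar.
\end{pf}

\subsection{The Finite Corners of $N$}\label{SecCorners}

\begin{defi}
A non-zero projection $q\in N$ of finite trace is {\bf flat} if there
are partial isometries $v_X\in N$, $X\in\R^m$, with $v_Xv_X^*=q$ and
$v_X^*v_X=\beta_X(q)$ such that
$$
\gamma_X(y):=v_X\beta_X(y)v_X^*
$$
is a continuous action of $\R^m$ on $qNq$.
\end{defi}

\begin{thm}\label{ThmMain}
Let $m\ge m_0$, and let $\Lambda$ be a second countable locally compact
group. Then $N$ is a ${\rm II}_\infty$ factor with separable predual,
$\beta$ is a trace preserving, strictly outer action of
$\R^m\times\Lambda$ on $N$, and $N$ contains no flat projection.
\end{thm}

\begin{pf}
By Proposition \ref{PropOuter} it remains to exclude flat projections.
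The type of $N$ then follows, because the unit of a finite factor and a
minimal projection would both be flat.

Assume that $q$ is flat. In Step 1 we normalise the $v_X$. In Steps 2 and
3 we use $S_0$ to find almost invariant subprojections of $q$ of
arbitrarily small trace. In Steps 4 and 5 we absorb the $v_X$ into the
regular representation and contradict Proposition \ref{PropNoSmall}. The
formula for $\gamma_X$ also defines a trace preserving automorphism of
$q\M_\infty q$, which we denote by the same symbol.

\step{1} We may assume that $X\mapsto v_X$ is Borel and that
\begin{equation}\label{EqProjCocycle}
v_X\beta_X(v_Y)=e^{i\omega(X,Y)}v_{X+Y}
\end{equation}
for a real bilinear form $\omega$.

\medskip
As $qNq$ is a factor, $\gamma_X$ determines $v_X$ up to a scalar. The set
of all possible pairs $(X,v_X)$ is closed in $\R^m\times L^2(N)$ and has
compact fibres, so it has a Borel section. The two partial isometries
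$v_X\beta_X(v_Y)$ and $v_{X+Y}$ then differ by a scalar Borel
$2$-cocycle. Every such cocycle of $\R^m$ is cohomologous to a continuous
bicharacter \cite{Kl}.

\step{2} For each $\delta>0$ there is a self-adjoint $z\in q\M_\infty q$
which has the standard semicircle distribution with respect to
$\Tr/\Tr(q)$ and satisfies $\|\gamma_X(z)-z\|_2\le\delta\|q\|_2$ for
$|X|\le1$.

\medskip
The formula $U_X\zeta:=v_X\beta_X(\zeta)$ defines unitaries on $qL^2(N)$,
and $U_Xv_Y$ is a scalar multiple of $v_{X+Y}$. Choose a probability
density $\varphi$ on $\R^m$ with
$\|\lambda_X\varphi-\varphi\|_1\le\delta^2$ for $|X|\le1$. The positive
trace class operator
$$
A:=\int_{\R^m}\varphi(Y)\,|v_Y\rangle\langle v_Y|\,dY
$$
on $qL^2(N)$ satisfies $\|U_XAU_X^*-A\|_1\le\delta^2\Tr(q)$. We put
$z:=\mathsf s(A^{1/2})$, with $\mathsf s$ from (\ref{EqIsometry}). This
is a self-adjoint element of $L^2(q\M_\infty q)$. By (S1),
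$\gamma_X(z)=\mathsf s(U_XA^{1/2}U_X^*)$, so the estimate follows from
the Powers--St\o rmer inequality.

To find the distribution, write $A^{1/2}=\sum_l|a_l\rangle\langle a_l|$
with orthogonal non-zero vectors $a_l\in qL^2(N)$. For $y\in qNq$,
acting by left multiplication, we have
${\rm tr}(Ay)=\int\varphi(Y)\Tr(v_Y^*yv_Y)\,dY=\Tr(y)$. This means
$$
\sum_l\|a_l\|_2^2\ a_la_l^*=q.
$$
In particular each $a_l$ is bounded. Let $z_d:=\sum_{l\le d}a_lS_0a_l^*$,
and let $\Psi_d$ and $e_{j,d}$ be as in (S3). The map $\Psi_d$ is
completely positive. By orthogonality,
$$
\Psi_d(1)=\Psi_d(q)=\sum_{l\le d}\|a_l\|_2^2\,a_la_l^*\nearrow q,
\qquad\Tr(\Psi_d(y))=\Tr(y\Psi_d(1)).
$$
So the $\Psi_d$ are uniformly bounded for the operator norm and for the
$1$-norm. Induction on $j$ now shows for $j\ge1$ that $e_{j,d}$ is
bounded and converges in $1$-norm to $c_jq$, where $c_0=1$, $c_1=0$ and
$c_j=\sum_{t=0}^{j-2}c_tc_{j-2-t}$. These are the moments of the standard
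semicircle law. By (S2) and (S3) the distribution of $z_d$ therefore
converges to this law. Since $z_d\to z$ in $2$-norm, $z$ has this
distribution, and in particular it is bounded.

\step{3} For each $0<\kappa<\Tr(q)$ there is a projection
$e\in q\M_\infty q$ with $\Tr(e)=\kappa$ and
$\|\gamma_X(e)-e\|_2\le\frac18\|e\|_2$ for $|X|\le1$.

\medskip
Let $\chi$ be the indicator function of a half line of semicircle measure
$\kappa/\Tr(q)$. Choose a Lipschitz function $\chi'$ such that
$\|\chi(z)-\chi'(z)\|_2\le\sqrt\kappa/32$ whenever $z\in q\M_\infty q$
is standard semicircular. For $z$ from Step 2 and $e:=\chi(z)$ we get
$$
\|\gamma_X(e)-e\|_2\le\sqrt\kappa/16+{\rm Lip}(\chi')\,\delta\|q\|_2,
$$
and $\chi'$ does not depend on $\delta$.

\step{4} Let $(u_Xf)(Y):=e^{-i\omega(X,Y-X)}f(Y-X)$. There is a non-zero
finite rank projection $F$ on $L^2(\R^m)$ with
$\|u_XFu_X^*-F\|_2\le\frac18\|F\|_2$ for $|X|\le1$.

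\medskip
Let $f_\nu(Y):=t^{-m/2}e^{2\pi i\,\nu\cdot Y/t}$, $\nu\in\mathbb Z^m$, be
the Fourier basis of $L^2([0,t]^m)\subset L^2(\R^m)$, and let $F$ project
onto the span of the $f_\nu$ with $\nu\in\{1,\dots,d\}^m$. Then
$$
\|u_XFu_X^*-F\|_2^2=2\sum_{\nu\in\{1,\dots,d\}^m}\|(1-F)u_Xf_\nu\|^2.
$$
The part of $u_Xf_\nu$ outside the cube has squared norm at most $m/t$.
The numbers $|\langle u_Xf_\nu,f_{\nu'}\rangle|$ depend only on $X$ and
$\nu'-\nu$, and for $|X|\le1$ they form a compact subset of
$\ell^2(\mathbb Z^m)$. So for fixed $t$ the right side is at most
$2d^m(m/t+o(1))$ as $d\to\infty$, uniformly in $X$. We take first $t$ and
then $d$ large.

\step{5} The contradiction.

\medskip
We regard the Borel function $Y\mapsto v_Y$ as a single multiplication
operator $w\in N\wot B(L^2(\R^m))$. This is the usual stabilisation
device; see \cite{Su}, and \cite{Sch} for Borel lifts of projective
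unitary cocycles. We have $ww^*=q\otimes1$, and by (\ref{EqProjCocycle})
$\tilde\beta_X(w)$ is the function
$$
Y\mapsto\beta_X(v_{Y-X})=e^{i\omega(X,Y-X)}\,v_X^*v_Y.
$$
Take $F$ from Step 4 and then $e$ from Step 3 with
$\kappa\cdot{\rm rank}(F)<1$. Then $p:=w^*(e\otimes F)w$ is a non-zero
projection in $\M_\infty\wot B(L^2(\R^m))$ with $\Tr(p)<1$, and
$$
\tilde\beta_X(p)=w^*\big(\gamma_X(e)\otimes u_XFu_X^*\big)w.
$$
Hence $\|\tilde\beta_X(p)-p\|_2\le\frac14\|p\|_2$ for $|X|\le1$. This
contradicts Proposition \ref{PropNoSmall}.
\end{pf}

\begin{cor}\label{CorMain}
Let $m\ge m_0$, and let $\Lambda$ be a second countable locally compact
group. Then $\R^m\times\Lambda$ has a strictly outer cocycle action
$(\alpha,u)$ on a ${\rm II}_1$ factor $M$ with separable predual such
that for no $0<t<\infty$ the induced kernel $\R^m\to{\rm Out}(M^t)$ lifts
to a continuous action. In particular $u$ is not a coboundary, not even
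modulo scalars.
\end{cor}

\begin{pf}
Let $q\in N$ be a projection of trace $t$. The projections $\beta_g(q)$
are unitarily equivalent to $q$. Since the quotient map from the Polish
group ${\rm U}(N)$ to its cosets modulo the stabiliser of $q$ has a Borel
section, there is a Borel family of partial isometries $w_g$ with
$w_gw_g^*=q$, $w_g^*w_g=\beta_g(q)$ and $w_0=q$. Then
$$
\alpha_g(y):=w_g\beta_g(y)w_g^*,\qquad
u_{g,h}:=w_g\beta_g(w_h)w_{gh}^*
$$
is a cocycle action on the ${\rm II}_1$ factor $qNq$. Its crossed product
is $q(N\rtimes_\beta\Gamma)q$, so it is strictly outer. If $y_X\in qNq$
were unitaries such that $\Ad(y_X)\alpha_X$ is a continuous action of
$\R^m$, then $v_X:=y_Xw_X$ would make $q$ flat. We define $M$ by $t=1$.
The other values of $t$ give $M^t$ with the induced kernel.
\end{pf}

\begin{rem}
The obstruction is invisible on countable subgroups. Strict outerness
implies that $\alpha_X$ is outer for $X\ne0$. So by Popa's theorem
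\cite[Thm.~0.1]{Po2} the restriction of $u$ to any countable subgroup of
$\R^m$, for instance to $\mathbb Q^m$, is a coboundary.
\end{rem}

\appendix
\section{Conventions and Standard Facts}

\subsection{Entropy}\label{SecAppEntropy}

Logarithms are natural, and random variables take values in standard
Borel spaces. Differential entropy refers to Lebesgue measure on $\R^n$
and to the measure of section \ref{SecModels} on tuples of words.
$D(Z\|\mu)$ is the relative entropy of the law of $Z$ with respect to
$\mu$. Besides the chain rule, positivity and data processing, we use the
following facts \cite{CT,Gr}.
\begin{itemize}
\item[$(i)$] If $\Theta$ takes finitely many values, conditioning on
$\Theta$ changes a mutual information or a conditional Shannon entropy by
at most $H(\Theta)$.
\item[$(ii)$] The average over $\theta$ of $D((Z|\Theta=\theta)\|\mu)$
equals $D(Z\|\mu)+I(\Theta:Z)$. In particular it bounds $I(\Theta:Z)$ for
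every probability measure $\mu$.
\item[$(iii)$] If $Z,Z'$ are conditionally independent given $(T,T')$,
then $I(Z,Z':T|T')\le I(Z:T|T')+I(Z':T|T')$.
\item[$(iv)$] $h(Z)\le-\E\log f(Z)$ for every probability density $f$.
\item[$(v)$] If $\xi,\xi'\in\R^n$ are bounded, independent and
identically distributed with finite entropy, then
$h(\xi+\xi')\ge h(\xi)+\frac n2\log2$. This is the Shannon--Stam entropy
power inequality.
\end{itemize}

\subsection{Traces}

The left von Neumann algebra of a Hilbert algebra $\fA$ carries a
faithful normal semifinite trace with $\Tr(y^*x)=\langle x,y\rangle$, and
its $L^2$-space is the completion of $\fA$ \cite[Part I, Ch.~5, 6]{Di}.
If $\fB\subset\fA$ is a $*$-subalgebra with weak closure $N$, then the
trace is semifinite on $N$ and $\fB$ is dense in $L^2(N)$. By Kaplansky's
density theorem, bounded elements of $L^2(N)$ are $2$-norm limits of
bounded sequences in $\fB$. The unit of $N$ may be smaller than that of
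the ambient algebra.

For self-adjoint $x,y\in L^2$ and a Lipschitz function $F$ with $F(0)=0$
one has $\|F(x)-F(y)\|_2\le{\rm Lip}(F)\|x-y\|_2$; the condition $F(0)=0$
is not needed if the trace is finite. For positive trace class operators
the Powers--St\o rmer inequality \cite{PS} states
$\|A^{1/2}-B^{1/2}\|_2^2\le\|A-B\|_1$.

\end{document}
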